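\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\sgc}{sgc}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Ex}[Thm]{Example}

\numberwithin{equation}{section}

\begin{document}

\title[Extending conjugacies between subshifts]{Extending conjugacies
  between subshifts of a mixing shift of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37B10. Secondary 37B15, 37B51}

\keywords{shift of finite type, automorphism, embedding, extension
  problem, periodic point, Rauzy graph, sign-gyration}

\begin{abstract}
  A conjugacy between two proper subshifts of a mixing shift of finite
  type is shown to extend to an automorphism of the ambient shift if
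  and only if its restriction to an explicit finite set of periodic
  points does. No assumption is made on the subshifts or on the
  conjugacy. In particular, a conjugacy between subshifts without
  periodic points always extends, to a product of two involutions. It
  also follows that the embeddings given by Krieger's theorem fall into
  finitely many classes under the automorphism group, and that
  extendability is decidable for sofic subshifts of a full shift.
\end{abstract}

\maketitle

\section{Introduction}

Krieger's embedding theorem~\cite{Krieger:1982} says that entropy and
the numbers of periodic points are the only obstructions to realizing a
subshift as a proper subshift of a mixing shift of finite type~$X$. It
does not say in how many ways this can be done. That question is the
\emph{extension problem}: given subshifts $Y$ and $Y'$ of $X$ and a
conjugacy $\varphi\colon Y\to Y'$, when is $\varphi$ the restriction of
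an automorphism of~$X$?

For finite $Y$ the problem goes back to a question of R.~F.~Williams,
and it has shaped the theory of the group $\Aut(X)$. Boyle and
Krieger~\cite{Boyle&Krieger:1987} introduced the sign and gyration
homomorphisms in order to study it. Extensions were constructed
in~\cite{Boyle&Krieger:1987,Boyle&Lind&Rudolph:1988,Nasu:1988,Boyle&Fiebig:1991},
and genuine obstructions were found in~\cite{Kim&Roush&Wagoner:1992}.
Finally, Kim, Roush and Wagoner~\cite{Kim&Roush&Wagoner:2000}
characterized the actions on finite subshifts of the \emph{inert}
automorphisms, those which act trivially on the dimension group.

Less is known when $Y$ is infinite. Boyle~\cite{Boyle:1988} proved that
$\varphi$ extends to an automorphism of every sufficiently high power of
the shift. The closest result to ours is the inert extension theorem of
Boyle and Krieger~\cite{Boyle&Krieger:1993}, which reduces the problem
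to finite subshifts when $\varphi$ is an inert automorphism of~$Y$. To
our knowledge, the problem has remained open for general conjugacies,
even when $Y$ has no periodic points. We recall the latter case being
attributed, as a question, to M.~Hochman.

In this paper we remove both the passage to powers and the inertness
hypothesis. Call a positive integer $n$ \emph{crowded} if $X\setminus Y$
contains at most one orbit of least period~$n$. When $Y\neq X$, only
finitely many integers are crowded. Our main result
(Theorem~\ref{t:main}) is that $\varphi$ extends to an automorphism of
$X$ if and only if its restriction to the periodic points of $Y$ of
crowded least period does. Thus the known sign-gyration obstructions are
the only ones. For a full shift they can be evaluated by a finite
computation (Corollary~\ref{c:full}). For general $X$ they depend, as
they already do for finite $Y$, on the range of the dimension
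representation, which is the subject of a separate problem
\cite[Section~4]{Boyle:2008} that we do not address. If $Y$ has no
periodic points, then $\varphi$ always extends
(Theorem~\ref{t:aperiodic}). We also obtain that a subshift of entropy
smaller than that of $X$ has only finitely many embeddings into $X$, up
to automorphisms of $X$ (Corollary~\ref{c:finiteness}).

The approach is to compare two embeddings of $Y$ with a third one. A
point of $Y$ is cut into cells, and each cell of its image may be
overwritten by a tag that records the point near that cell. As the cells
can be overwritten independently of one another, overwriting all of them
is an involution of a kind that extends to $X$. Once all cells are
overwritten, no trace of the original embedding remains, except near
points of small period. The cells and tags are adapted from Krieger's
marker construction~\cite{Krieger:1982}. The involutions are instances
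of Salo's gate lattices~\cite{Salo:2022}, and they play the role that
simple automorphisms play in Nasu's work~\cite{Nasu:1988}. A second
argument, a variation on the exchange of periodic orbits
in~\cite{Boyle&Lind&Rudolph:1988}, makes the meaning of ``small period''
independent of the embeddings. Up to and including
Corollary~\ref{c:finiteness}, only textbook facts are used. The theorem
of Kim, Roush and Wagoner is needed afterwards, to identify the periods
that matter.

\section{Subshifts and their finite type approximations}

\subsection{Subshifts and codes}

Our reference for symbolic dynamics is~\cite{Lind&Marcus:1995}. A
\emph{subshift} is a nonempty closed subset $Y$ of $A^\ZZ$, with $A$
finite, such that $\sigma(Y)=Y$, where $(\sigma y)_i=y_{i+1}$. The word
read by $y$ on an interval $I$ of integers is denoted $y_I$. We write
$L(Y)$ for the set of blocks of points of $Y$, $L_n(Y)$ for the set of
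those of length $n$, and $h(Y)=\lim\frac1n\log|L_n(Y)|$ for the entropy.
Let $Q_n(Y)$ be the set of points of $Y$ of least period $n$, and put
\[
  P_N(Y)=\bigcup_{n<N}Q_n(Y).
\]
Note that $|Q_n(Y)|\leq|L_n(Y)|$. A word is \emph{primitive} if it is
not a power of a shorter word. The rotations of a primitive word are
pairwise distinct.

A \emph{code} is a continuous map $f$ between subshifts that commutes
with $\sigma$. Every code has a \emph{radius}, that is, an integer $r$
such that $f(y)_i$ is a function of $y_{[i-r,i+r]}$. An
\emph{embedding} is an injective code, a \emph{conjugacy} is a bijective
code, and an \emph{automorphism} is a conjugacy of a subshift with
itself. By an \emph{involution} we mean a map whose square is the
identity.

\subsection{Approximation by Rauzy graphs}

Let $Y^{(m)}$ be the set of sequences all of whose blocks of length $m$
belong to $L(Y)$. These are the sequences spelled by the bi-infinite
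paths in the Rauzy graph of $Y$ with vertex set $L_{m-1}(Y)$ and edge
set $L_m(Y)$. The subshifts $Y^{(m)}$ decrease to $Y$, and $Y$ is a
\emph{shift of finite type} (SFT) if $Y=Y^{(m)}$ for some $m$. In that
case, a word of length at least $m$ belongs to $L(Y)$ as soon as its
blocks of length $m$ do. A subshift conjugate to an SFT is an SFT.

\begin{Lemma}\label{l:approx}
  Let $f$ be an embedding of a subshift $Y$ into an SFT $Z$, and let
  $N\geq1$. For all large $m$, the map $f$ extends to an embedding
  $Y^{(m)}\to Z$, and $P_N(Y^{(m)})=P_N(Y)$.
\end{Lemma}

\begin{proof}
  Let $r$ be a radius for both $f$ and $f^{-1}\colon f(Y)\to Y$, and
  suppose that $Z=Z^{(k)}$. If $m\geq\max\{k+2r,4r+1\}$, then the local
  rule of $f$ maps $Y^{(m)}$ into $Z$, and the local rule of $f^{-1}$
  undoes it. The last assertion holds because $P_N(A^\ZZ)$ is finite.
\end{proof}

\subsection{The ambient shift}

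Throughout the paper, $X$ is a mixing SFT with more than one point. Up
to conjugacy, we may assume that $X$ is the set of bi-infinite edge
paths in a finite directed graph whose adjacency matrix is primitive,
with spectral radius $\lambda>1$. For $x\in X$, we denote by
$\iota_i(x)$ the initial vertex of the edge $x_i$. Fix a vertex $o$ and
an integer $T\geq1$ such that, for all vertices $a,a'$ and every
$t\geq T$, there is a path of length $t$ from $a$ to $a'$. Choose one
such path $\kappa(a,a',t)$.

We use the following standard facts
\cite[Chapters~4 and~6]{Lind&Marcus:1995}. Periodic points are dense in
$X$, and $|Q_n(X)|\sim\lambda^n$. The number of closed paths of length
$n$ at $o$ is asymptotic to a positive multiple of $\lambda^n$. A
subshift of $X$ is proper if and only if its entropy is less than
$h(X)=\log\lambda$. In particular, a finite union of proper subshifts is
proper. Note also that each proper subshift $Z$ is contained in a proper
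SFT of $X$, namely $Z^{(m)}$ for large $m$.

\begin{Lemma}\label{l:loops}
  Let $1<\mu<\lambda$. There are an integer $b$ and a set $\Lambda$ of
  closed paths of length $b$ at $o$, with $|\Lambda|>\mu^b+1$, such that
  the subshift $Z_\Lambda$ of all bi-infinite concatenations of elements
  of $\Lambda$ is a proper subshift of~$X$.
\end{Lemma}

\begin{proof}
  Take $\mu<\nu<\lambda$. For large $b$ we may choose $\Lambda$ with
  $\lfloor\nu^b\rfloor>\mu^b+1$ elements, and then
  $h(Z_\Lambda)\leq\log\nu$.
\end{proof}

\section{Switches}

A \emph{switch} on a subshift $W$ is a continuous involution
$\tau\colon W\to W$ which changes only the coordinates in some fixed
finite set, and whose translates $\tau_i=\sigma^{-i}\tau\sigma^i$
($i\in\ZZ$) commute with one another. By continuity, there is an integer
$\rho$ such that $\tau_i$ reads and changes only the coordinates in
$[i-\rho,i+\rho]$.

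Consider the involutions $\prod_{|i|\leq n}\tau_i$. If
$n\geq|j|+\rho$, then, applying first the factors with $|i-j|\leq\rho$,
we see that
\[
  \Bigl(\prod_{|i|\leq n}\tau_i\Bigr)(x)_j
  =\Bigl(\prod_{|i-j|\leq\rho}\tau_i\Bigr)(x)_j .
\]
Hence these involutions converge uniformly to a code
$\hat\tau\colon W\to W$, which is again an involution. We denote by
$\Sw(W)$ the subgroup of $\Aut(W)$ generated by the maps $\hat\tau$. If
$F\colon W\to W'$ is a conjugacy, then $F\tau F^{-1}$ is a switch on
$W'$, because $F$ has a radius, and the corresponding automorphism is
$F\hat\tau F^{-1}$.

The interest of switches is that they always extend.

\begin{Prop}\label{p:switch}
  Let $W\subseteq W'$ be SFTs, let $\tau$ be a switch on $W$, and let
  $E$ be a finite set of periodic points of $W'\setminus W$. There is a
  switch $\tau'$ on $W'$ such that $\hat\tau'$ extends $\hat\tau$ and
  fixes every point of $E$. In particular, every element of $\Sw(W)$
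  extends to an element of $\Sw(W')$.
\end{Prop}

\begin{proof}
  Choose $K$ such that $W=W^{(K)}$ and $W'=(W')^{(K)}$, and let
  $R\geq3\rho+K$. For $x\in W'$, put
  \[
    \Delta(x)=\{j\in\ZZ: x_{[j,j+K)}\notin L(W)\}.
  \]
  Say that $i$ is \emph{active} for $x$ if $x_{[i-R,i+R]}\in L(W)$. This
  is equivalent to $\Delta(x)\cap[i-R,i+R-K+1]=\emptyset$. We take $R$
  so large that no point of $E$ has an active site.

  If $0$ is not active for $x$, let $\tau'(x)=x$. Otherwise, choose
  $w\in W$ which agrees with $x$ on $[-R,R]$, and let $\tau'(x)$ agree
  with $\tau(w)$ on $[-R,R]$ and with $x$ elsewhere. The result is
  obtained by applying the local rule of $\tau$ to $x_{[-\rho,\rho]}$,
  so it does not depend on $w$. An interval of length $K$ which meets
  $[-\rho,\rho]$ is contained in $[-R,R]$, and on it both $x$ and
  $\tau'(x)$ read words of $L(W)$. Therefore, in all cases,
  \[
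    \tau'(x)\in W'\qquad\text{and}\qquad\Delta(\tau'(x))=\Delta(x).
  \]
  Thus no translate of $\tau'$ changes the set of active sites. In
  particular, the continuous map $\tau'$ is an involution.

  We check that $\tau'_i\tau'_j(x)=\tau'_j\tau'_i(x)$. This is clear if
  $i$ or $j$ is not active, so suppose that both are. If $|i-j|>2\rho$,
  the two local rules are applied on disjoint intervals. If
  $|i-j|\leq2\rho$, both are applied inside $[i-R,i+R]$, where $x$
  agrees with a point of $W$, and the equality follows from
  $\tau_i\tau_j=\tau_j\tau_i$. Hence $\tau'$ is a switch. Its translates
  restrict to those of $\tau$ on $W$ and fix the points of~$E$.
\end{proof}

\section{Embeddings into a fixed proper subshift}

In this section we compare two embeddings whose images lie in a given
proper subshift $Z$ of $X$.

\subsection{Tags}\label{sec:tags}

Choose $\mu$ with $e^{h(Z)}<\mu<\lambda$, take $b$ and $\Lambda$ as in
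Lemma~\ref{l:loops}, and single out an element $z$ of $\Lambda$. Since
$Z\cup Z_\Lambda$ is proper, there is a closed path $c$, primitive as a
word, such that the periodic point $c^\infty$ lies outside it. Let $K$
be such that no block of length $K$ of $c^\infty$ belongs to
$L(Z\cup Z_\Lambda)$. Some vertex visited by $c$ has two outgoing edges,
as the graph is strongly connected and is not a cycle. After rotating
$c$, we may assume that there is an edge $e$ which leaves the initial
vertex $a_0$ of $c$ and is not the first edge of $c$. Let $a_1$ be the
terminal vertex of $e$. The \emph{marker} is the path $M=c^Je$, where
$J$ is chosen so that
\begin{equation}\label{eq:J}
  (J-2)|c|\geq 2K+3T+b.
\end{equation}

For large $\ell$, write
\[
  \ell=|M|+2T+(j(\ell)+1)b+t(\ell),\qquad T\leq t(\ell)<T+b.
\]
At most $b$ values of $\ell$ share the same $j(\ell)$, and
$|\Lambda|-1>\mu^b$. Hence there are an integer $N_Z\geq2$ and pairwise
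disjoint sets $D_\ell\subseteq(\Lambda\setminus\{z\})^{j(\ell)}$, for
$\ell\geq N_Z$, such that
\begin{equation}\label{eq:messages}
  |D_\ell|\geq\mu^\ell\geq|Q_\ell(Z)|\qquad(\ell\geq N_Z).
\end{equation}
For $w\in D_\ell$ and vertices $a,a'$, the \emph{tag from $a$ to $a'$
with message $w$} is the following path of length $\ell$:
\begin{equation}\label{eq:tag}
  \kappa(a,a_0,T)\;M\;\kappa(a_1,o,T)\;wz\;\kappa(o,a',t(\ell)).
\end{equation}
A \emph{tagging} of a point $x\in X$ is a family of pairwise disjoint
finite intervals, each with a message, such that $x$ reads on each of
them a tag with that message, and $x$ reads a word of $L(Z)$ on every
finite interval which meets none of them.

\begin{Lemma}\label{l:tags}
  A point of $X$ has at most one tagging.
\end{Lemma}

\begin{proof}
  Consider a tagging of $x$. Call an occurrence of $M$ in $x$
  \emph{genuine} if it is the one displayed in~\eqref{eq:tag} in one of
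  the tags. We claim that all occurrences are genuine.

  An interval which meets no genuine occurrence splits into at most five
  pieces. In order, they read parts of $\kappa(a_1,o,T)$, of a word
  $wz\in L(Z_\Lambda)$, of the last connecting path of a tag, of a word
  of $L(Z)$, and of the first connecting path of the next tag. So, if
  $x$ reads a block of $c^\infty$ on such an interval, then its length
  is less than $2K+3T+b$.

  Suppose that $M$ occurs at position $s$, and let $I=[s,s+J|c|)$. By
  \eqref{eq:J}, the interval obtained from $I$ by deleting $|c|$
  positions at each end meets a genuine occurrence, say the one at
  position $s'$. Since $M$ is longer than $I$, that occurrence covers
  more than $|c|$ positions of $I$. Hence $I$ and $[s',s'+J|c|)$ share
  at least $|c|$ positions, and the primitivity of $c$ gives
  $s\equiv s'\pmod{|c|}$. If $s\neq s'$, then the final edge $e$ of the
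  earlier occurrence lies at the beginning of a copy of $c$ in the later
  one, contrary to the choice of $e$. This proves the claim.

  The genuine occurrences are therefore determined by $x$. After each of
  them, skip $T$ edges and read blocks of length $b$ until $z$ appears.
  This yields the message $w$. The message determines $\ell$, and hence
  the interval of the tag.
\end{proof}

\subsection{Cells}

The next lemma is a form of Krieger's marker
lemma~\cite{Krieger:1982}. We include the proof because we need precise
control along periodic stretches.

\begin{Lemma}\label{l:cells}
  Let $Y$ be a subshift, and let $2\leq N\leq H$ and $r\geq0$ be
  integers. One can assign to each $y\in Y$ a set $C(y)\subseteq\ZZ$,
  meeting every interval of length $2H$, so that the map sending $y$ to
  the indicator sequence of $C(y)$ is a code, and so that consecutive
  elements $i<i+\ell$ of $C(y)$ always satisfy one of the following
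  conditions:
  \begin{enumerate}
  \item\label{it:long} $\ell\geq H$;
  \item\label{it:medium} $N\leq\ell<H$, and $y$ agrees on
    $[i-r,i+\ell+r)$ with a point of $Q_\ell(Y)$;
  \item\label{it:short} $\ell=1$, and $y$ agrees on $[i-r,i+r]$ with a
    point of $P_N(Y)$.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  There are finitely many sequences of period less than $H$ over the
  alphabet of $Y$. We may therefore choose $k\geq2H+r$ such that every
  word of $L(Y)$ of length at least $2k+1$ which has a period less than
  $H$ is a block of a point of $P_H(Y)$.

  Say that $i$ is a \emph{periodic site} of $y$ if $y$ agrees on
  $[i-k,i+k]$ with a point $p_i\in P_H(Y)$. By the theorem of Fine and
  Wilf~\cite{Fine&Wilf:1965}, two points of $P_H(Y)$ which agree on $2H$
  consecutive coordinates are equal. So $p_i$ is unique. Moreover, if
  $i<j<i+H$ are periodic sites, then $p_i=p_j$, and all sites between
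  them are periodic, with this same point. Choose a base point in each
  orbit contained in $P_H(Y)\setminus P_N(Y)$. Let $C_0(y)$ be the set
  of periodic sites $i$ such that $p_i\in P_N(Y)$ or $\sigma^i(p_i)$ is
  a base point.

  Put $k'=k+H$, and let $u_1,\ldots,u_s$ be the words of $L_{2k'+1}(Y)$
  which have no period less than $H$. Distinct occurrences of the same
  $u_t$ are at distance at least $H$. For $t=1,\ldots,s$, obtain
  $C_t(y)$ from $C_{t-1}(y)$ by adding all $i$ at distance at least $H$
  from $C_{t-1}(y)$ such that $y_{[i-k',i+k']}=u_t$. Let $C(y)=C_s(y)$.
  This defines a code, and each element of $C(y)\setminus C_0(y)$ is at
  distance at least $H$ from all other elements of $C(y)$.

  Let $i\in\ZZ$. If $y_{[i-k',i+k']}$ is one of the $u_t$, then $i$ is
  at distance less than $H$ from $C(y)$. Otherwise, all sites in
  $[i,i+H)$ are periodic, with the same point, and one of them belongs
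  to $C_0(y)$. Thus $C(y)$ meets every interval of length $2H$.

  Finally, let $i<i+\ell$ be consecutive in $C(y)$, with $\ell<H$. Both
  belong to $C_0(y)$. Hence all sites in $[i,i+\ell]$ are periodic, with
  the same point $p$, and $y$ agrees with $p$ on $[i-k,i+\ell+k]$. If
  $p\in P_N(Y)$, then $\ell=1$. Otherwise, $\ell$ is the least period
  of~$p$.
\end{proof}

The intervals $[i,i+\ell)$ of Lemma~\ref{l:cells} are the \emph{cells}
of $y$. A cell is \emph{short} if $\ell=1$, and \emph{long} otherwise.
Long cells have length at least $N$.

\subsection{Overwriting the cells}

We can now compare two embeddings. It is important that the integer
$N_Z$ in the following statement does not depend on their radii.

\begin{Prop}\label{p:fixed-Z}
  For every proper subshift $Z$ of $X$, there is an integer $N_Z$ with
  the following property. If $Y$ is a subshift and $f,f'\colon Y\to Z$
  are embeddings which agree on $P_{N_Z}(Y)$, then there are switches
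  $\tau$ and $\tau'$ on $X$ such that $f'=\hat\tau'\circ\hat\tau\circ f$.
\end{Prop}

\begin{proof}
  Enlarging $Z$, we may assume that it is an SFT. Let $N=N_Z$ and $\mu$
  be as in Subsection~\ref{sec:tags}. By Lemma~\ref{l:approx}, applied
  to $f$ and $f'$, we may also assume that $Y$ is an SFT. Let $r$ be a
  common radius for $f$, $f'$ and their inverses. Since
  $h(Y)\leq h(Z)<\log\mu$, there is $H\geq N$ such that
  $|L_{\ell+2r}(Y)|\leq\mu^\ell$ for all $\ell\geq H$. Apply
  Lemma~\ref{l:cells} with these $N$, $H$ and $r$.

  The \emph{content} of a long cell $[i,i+\ell)$ of $y$ is the word
  $y_{[i-r,i+\ell+r)}$. Cells of a given length $\ell\geq N$ have at most
  $\mu^\ell$ possible contents. For $\ell\geq H$, this holds by the
  choice of $H$. For $\ell<H$, condition~\eqref{it:medium} of
  Lemma~\ref{l:cells} bounds their number by
  $|Q_\ell(Y)|\leq|Q_\ell(Z)|\leq\mu^\ell$. In view
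  of~\eqref{eq:messages}, we may assign distinct messages in $D_\ell$ to
  these contents.

  Let $\Omega$ be the set of pairs
  $(y,\varepsilon)\in Y\times\{0,1\}^\ZZ$ such that $\varepsilon_i=0$
  unless a long cell of $y$ begins at $i$. This is a local condition, so
  $\Omega$ is an SFT. Say that the cell beginning at $i$ is \emph{on} if
  $\varepsilon_i=1$. For $i\in C(y)$, put
  \[
    v_i=
    \begin{cases}
      o&\text{if the cells containing $i-1$ and $i$ are both on},\\
      \iota_i(f(y))&\text{otherwise}.
    \end{cases}
  \]
  We define $F(y,\varepsilon)$ cell by cell. On a cell $[i,i+\ell)$
  which is not on, it agrees with $f(y)$. On a cell $[i,i+\ell)$ which is
  on, it reads the tag from $v_i$ to $v_{i+\ell}$ whose message is the
  one assigned to the content of the cell. In both cases we get a path
  from $v_i$ to $v_{i+\ell}$. As cells have bounded length,
  $F\colon\Omega\to X$ is a code. Note that $F(y,0)=f(y)$.

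  The code $F$ is injective. Indeed, the cells which are on form a
  tagging of $x=F(y,\varepsilon)$. By Lemma~\ref{l:tags}, the point $x$
  determines these cells and their contents. It therefore determines
  $\varepsilon$, and also $y_j$ whenever $[j-r,j+r]$ meets a cell which
  is on. For every other $j$, the points $x$ and $f(y)$ agree on
  $[j-r,j+r]$, and the local rule of $f^{-1}$ gives $y_j$. Consequently,
  $F(\Omega)$ is an SFT conjugate to $\Omega$.

  Let $\theta\colon\Omega\to\Omega$ change $\varepsilon_0$ if a long
  cell of $y$ begins at $0$, and do nothing otherwise. Then $\theta$ is a
  switch, and $\hat\theta(y,0)=(y,\varepsilon^y)$, where in
  $\varepsilon^y$ all long cells are on. Applying
  Proposition~\ref{p:switch} to the switch $F\theta F^{-1}$ on
  $F(\Omega)$, we obtain a switch $\tau$ on $X$ such that
  \[
    \hat\tau(f(y))=F(y,\varepsilon^y)\qquad(y\in Y).
  \]
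  The same construction for $f'$, with the same cells and messages,
  gives a code $F'$ and a switch $\tau'$ on $X$ such that
  $\hat\tau'(f'(y))=F'(y,\varepsilon^y)$.

  It remains to show that $F(y,\varepsilon^y)=F'(y,\varepsilon^y)$. If
  $\{i\}$ is a short cell, then $y$ agrees on $[i-r,i+r]$ with some
  $p\in P_N(Y)$, whence
  \[
    f(y)_i=f(p)_i=f'(p)_i=f'(y)_i.
  \]
  So the two points agree on short cells. Each vertex $v_i$ is either
  $o$, when it separates two long cells, or an end of the edge read on
  an adjacent short cell. It is thus the same in both constructions, and
  so are the tags on the long cells. Hence
  $\hat\tau\circ f=\hat\tau'\circ f'$, and the result follows since
  $\hat\tau'$ is an involution.
\end{proof}

\section{An application: subshifts without periodic points}

Proposition~\ref{p:fixed-Z} already settles the extension problem when
there are no periodic points, and in particular for infinite minimal
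subshifts.

\begin{Thm}\label{t:aperiodic}
  Let $Y$ and $Y'$ be subshifts of $X$ without periodic points. Every
  conjugacy $\varphi\colon Y\to Y'$ is the restriction of a product of
  two involutions in $\Aut(X)$.
\end{Thm}

\begin{proof}
  The subshift $Z=Y\cup Y'$ is proper. Apply
  Proposition~\ref{p:fixed-Z} to the inclusion of $Y$ and to $\varphi$.
\end{proof}

\begin{Cor}
  Two subshifts of $X$ without periodic points are conjugate if and only
  if they lie in the same orbit of $\Aut(X)$. For such a subshift $Y$,
  the stabilizer of $Y$ in $\Aut(X)$ maps onto $\Aut(Y)$.\qed
\end{Cor}

\section{Moving periodic orbits}

In the presence of periodic points, Proposition~\ref{p:fixed-Z} is not
enough. If we compose $f$ with an automorphism of $X$ to make it agree
with $f'$ on $P_{N_Z}(Y)$, then its image may leave $Z$, and the integer
$N_Z$ has to be increased. We avoid this circle by moving periodic
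orbits inside a proper subshift that is chosen in advance.

Let $\Theta_n$ be the edge shift of the graph formed by two cycles of
length $n$ with exactly one common vertex. Suppose that $p,q\in Q_n(X)$
satisfy $\iota_i(p)=\iota_i(q)$. Labeling the two cycles by the closed
paths $p_{[i,i+n)}$ and $q_{[i,i+n)}$ defines a code $\Theta_n\to X$. If
this code is injective, we call its image $B$ a \emph{bridge of length
$n$ from $p$ to $q$, based at $i$}. A bridge is an SFT, and it inherits
the following properties from $\Theta_n$.
\begin{enumerate}
\item[(B1)] The periods of its periodic points are multiples of $n$, and
  $Q_n(B)$ is the union of the orbits of $p$ and $q$.
\item[(B2)] One has $|Q_m(B)|\leq n2^{m/n}$ for all $m$, and
  $h(B)=(\log2)/n$.
\item[(B3)] There is a switch $\tau$ on $B$ with $\hat\tau(p)=q$.
\end{enumerate}
For (B3), take the switch on $\Theta_n$ which, when a traversal of one
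of the two cycles begins at coordinate $0$, replaces it by the other
cycle.

\begin{Lemma}\label{l:bridge}
  Let $p\in Q_n(X)$ and $i\in\ZZ$. For all but at most $3n$ of the points
  $q\in Q_n(X)$ with $\iota_i(q)=\iota_i(p)$, there is a bridge from $p$
  to $q$ based at~$i$.
\end{Lemma}

\begin{proof}
  The words $u=p_{[i,i+n)}$ and $v=q_{[i,i+n)}$ are primitive. Discard
  $q$ if $v=u$, or if $v$ occurs in one of $uu$, $uv$, $vu$ at an offset
  $j$ with $0<j<n$. Each of these conditions, for a given $j$, determines
  $v$. For instance, the equation $v=u_{[j,n)}v_{[0,j)}$ determines the
  letters of $v$ from left to right, and $v=v_{[j,n)}u_{[0,j)}$
  determines them from right to left. So at most $3n$ points are
  discarded.

  Suppose that $q$ is not discarded. By primitivity, $v$ does not occur
  in $vv$ at an offset $0<j<n$ either. If a bi-infinite sequence had two
  factorizations over $\{u,v\}$ with different cutting positions, then
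  neither could use $v$, and this would contradict the primitivity of
  $u$. Since $u\neq v$, the code $\Theta_n\to X$ is injective.
\end{proof}

\begin{Prop}\label{p:periodic}
  Let $Y$ be a subshift with $h(Y)<h(X)$. There is an integer $N$ with
  the following property. If $f,f'\colon Y\to X$ are embeddings which
  agree on $P_N(Y)$, then there is a proper SFT $Z$ of $X$, containing
  $f(Y)\cup f'(Y)$, such that for every $H$ there are
  $\alpha,\alpha'\in\Sw(Z)$ for which $\alpha\circ f$ and
  $\alpha'\circ f'$ agree on $P_H(Y)$.
\end{Prop}

\begin{proof}
  Choose $\mu$ with $\max\{e^{h(Y)},\lambda^{1/2}\}<\mu<\lambda$, and
  take $b$ and $\Lambda$ as in Lemma~\ref{l:loops}. For $n\geq3T$, write
  $n=2T+j_nb+t_n$ with $T\leq t_n<T+b$. Choose $N_0$ with
  $2^{1/N_0}\lambda^{1/2}<\mu$, and then $N\geq\max\{N_0,3T\}$ such that
  \begin{equation}\label{eq:count}
    |\Lambda|^{j_n}>6n+3|Q_n(Y)|
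    +\bigl(1+2\cdot2^{n/N_0}\bigr)\sum_{m\leq n/2}|Q_m(X)|
    \qquad(n\geq N).
  \end{equation}
  This is possible because the left side is eventually larger than
  $\mu^n$, while the right side is $o(\mu^n)$.

  Let $f$ and $f'$ be as in the statement. List representatives
  $y_1,y_2,\ldots$ of the periodic orbits of $Y$ of least period at least
  $N$, so that their least periods satisfy $n_1\leq n_2\leq\cdots$. The
  list may be finite or empty. We choose recursively a point
  $q_s\in Q_{n_s}(X)$, a bridge $B_s$ from $f(y_s)$ to $q_s$ based at
  $0$, and a bridge $B'_s$ from $f'(y_s)$ to $q_s$ based at $T$, in such
  a way that
  \begin{equation}\label{eq:fresh}
    q_s\notin f(Y)\cup f'(Y)\cup\bigcup_{t<s}(B_t\cup B'_t).
  \end{equation}
  Put $n=n_s$, $a=\iota_0(f(y_s))$ and $a'=\iota_T(f'(y_s))$. The
  candidates for $q_s$ are the $|\Lambda|^{j_n}$ points $q$ such that
  $\sigma^n(q)=q$ and
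  \begin{equation}\label{eq:candidate}
    q_{[0,n)}=\kappa(a,a',T)\;\kappa(a',o,T)\;w\;\kappa(o,a,t_n),
    \qquad w\in\Lambda^{j_n}.
  \end{equation}
  They satisfy $\iota_0(q)=a$ and $\iota_T(q)=a'$. At most
  $\sum_{m\leq n/2}|Q_m(X)|$ of them have least period less than $n$.
  Among the others, at most $6n$ fail to give both bridges, by
  Lemma~\ref{l:bridge}. By (B1), at most $3|Q_n(Y)|$ lie in $f(Y)$, in
  $f'(Y)$, or in an earlier bridge of length $n$. An earlier bridge of
  length $m<n$ meets $Q_n(X)$ only if $m\leq n/2$. There are at most
  $2|Q_m(X)|/m$ earlier bridges of length $m$, and by (B2) each of them
  contains at most $m2^{n/N_0}$ points of $Q_n(X)$. By~\eqref{eq:count},
  some candidate remains, and the recursion continues.

  We next show that all these bridges lie in one proper subshift. The
  subshift $Z_0=f(Y)\cup f'(Y)\cup Z_\Lambda$ is proper, so there is a
  word $w_0\in L(X)\setminus L(Z_0)$. Put $d=|w_0|+2T+b$. A point of one
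  of our bridges of length $n$ is a concatenation of words of length
  $n$. By~\eqref{eq:candidate}, each of them belongs to $L(Z_0)$ after
  deletion of at most $2T+b$ letters at each end. Hence all occurrences
  of $w_0$ in that point begin within distance $d$ of a single coset of
  $n\ZZ$. Choose a word $w_1=w_0gw_0\in L(X)$ with $|w_0g|>2d$. Then
  $w_1$ does not occur in those of our bridges whose length exceeds
  $|w_0g|+2d$. The remaining ones are finite in number, and they are
  proper by (B2), since $2^{1/N}<\lambda$. It follows that there is a
  proper SFT $Z$ of $X$ which contains $Z_0$ and all the bridges $B_s$
  and $B'_s$.

  Now let $H$ be given, and let $y_1,\ldots,y_k$ be the listed points of
  least period less than $H$. By (B3) and Proposition~\ref{p:switch},
  for each $s\leq k$ there is $\beta_s\in\Sw(Z)$ which maps $f(y_s)$ to
  $q_s$ and fixes every point of $P_H(Z)\setminus B_s$. Put
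  \[
    \alpha=\beta_1\circ\beta_2\circ\cdots\circ\beta_k .
  \]
  If $t>s$, then $f(y_s)\notin B_t$. Indeed, as $n_s\leq n_t$,
  property (B1) would otherwise place $f(y_s)$ in the orbit of $f(y_t)$
  or of $q_t$, contradicting the injectivity of $f$ or~\eqref{eq:fresh}.
  If $t<s$, then $q_s\notin B_t$, by~\eqref{eq:fresh}. Therefore
  $\alpha(f(y_s))=q_s$ for all $s\leq k$. Moreover, $\alpha$ fixes the
  points of $P_H(Z)$ of least period less than $N$, since they lie in no
  bridge. In the same way, the bridges $B'_s$ give $\alpha'\in\Sw(Z)$
  which fixes those points and maps $f'(y_s)$ to $q_s$ for all
  $s\leq k$. Thus $\alpha\circ f$ and $\alpha'\circ f'$ agree on
  $P_H(Y)$.
\end{proof}

\section{The extension theorem}

\subsection{Reduction to finitely many periodic points}

We now put together Propositions~\ref{p:fixed-Z} and~\ref{p:periodic}.

\begin{Thm}\label{t:uniqueness}
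  Let $Y$ be a subshift with $h(Y)<h(X)$. There is an integer $N$,
  depending only on $X$ and $Y$, such that any two embeddings
  $f,f'\colon Y\to X$ which agree on $P_N(Y)$ satisfy $f'=\gamma\circ f$
  for some $\gamma\in\Sw(X)$. In particular, $\gamma$ is a product of
  involutions.
\end{Thm}

\begin{proof}
  Take $N$ and $Z$ from Proposition~\ref{p:periodic}, and apply that
  proposition with $H=N_Z$. The embeddings $\alpha\circ f$ and
  $\alpha'\circ f'$ take values in $Z$ and agree on $P_{N_Z}(Y)$. By
  Proposition~\ref{p:fixed-Z}, they differ by an element of $\Sw(X)$.
  Finally, $\alpha$ and $\alpha'$ extend to elements of $\Sw(X)$, by
  Proposition~\ref{p:switch}.
\end{proof}

\begin{Cor}\label{c:reduction}
  Let $Y$ be a proper subshift of $X$, and let $N$ be as in
  Theorem~\ref{t:uniqueness}. An embedding $\varphi\colon Y\to X$
  extends to an automorphism of $X$ if and only if its restriction to
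  $P_N(Y)$ does.
\end{Cor}

\begin{proof}
  If $\delta\in\Aut(X)$ agrees with $\varphi$ on $P_N(Y)$, apply
  Theorem~\ref{t:uniqueness} to $\delta|_Y$ and $\varphi$. The converse
  is trivial.
\end{proof}

Since there are only finitely many maps from $P_N(Y)$ to $P_N(X)$, we
also get the following complement to Krieger's theorem.

\begin{Cor}\label{c:finiteness}
  If $h(Y)<h(X)$, then $\Aut(X)$ has finitely many orbits on the set of
  embeddings of $Y$ into $X$. If $Y$ is a proper subshift of $X$, then
  the automorphisms of $Y$ which extend to automorphisms of $X$ form a
  subgroup of finite index in $\Aut(Y)$.\qed
\end{Cor}

\subsection{The periods that matter}

We recall the invariants of~\cite{Boyle&Krieger:1987}. Let $\pi$ be a
permutation of $Q_n(X)$ which commutes with $\sigma$. Choose
representatives $x_1,\ldots,x_k$ of the orbits, and write
$\pi(x_i)=\sigma^{r_i}(x_{\xi(i)})$. The \emph{sign}
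$s_n(\pi)\in\ZZ/2\ZZ$ is the parity of the permutation $\xi$, and the
\emph{gyration number} is $g_n(\pi)=\sum_ir_i\in\ZZ/n\ZZ$. Both are zero
if $Q_n(X)$ is empty. They do not depend on the representatives, and
they are homomorphisms. If $\pi$ is defined on all points of least
period at most $n$, put
\[
  \sgc_n(\pi)=g_n(\pi)+\sum_{j\geq1,\ 2^j\mid n}\frac n2\,s_{n/2^j}(\pi)
  \in\ZZ/n\ZZ .
\]
We use the following results of Kim, Roush and Wagoner.

\begin{Thm}[\cite{Kim&Roush&Wagoner:1992,Kim&Roush&Wagoner:2000}]
  \label{t:KRW}
  Every inert automorphism $\delta$ of $X$ satisfies $\sgc_n(\delta)=0$
  for all $n$. Conversely, let $\pi$ be a permutation of the set of all
  periodic points of $X$ which commutes with $\sigma$ and satisfies
  $\sgc_n(\pi)=0$ for all $n$. Then, for every $N$, some inert
  automorphism of $X$ agrees with $\pi$ on $P_N(X)$.
\end{Thm}

Let $Y$ be a proper subshift of $X$. Recall that $n$ is \emph{crowded}
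if $Q_n(X)\setminus Y$ contains at most one orbit. Since
$|Q_n(X)|\sim\lambda^n$ and $h(Y)<\log\lambda$, there are only finitely
many crowded integers. Hence the set
\[
  Y_{\mathrm{cr}}=\bigcup_{n\text{ crowded}}Q_n(Y)
\]
is finite, and possibly empty. We may now state our main result.

\begin{Thm}\label{t:main}
  Let $Y$ be a proper subshift of a mixing SFT $X$, and let $\varphi$ be
  a conjugacy from $Y$ onto a subshift of $X$. Let $m\geq1$ be an upper
  bound for the crowded integers. The following conditions are
  equivalent:
  \begin{enumerate}
  \item\label{it:ext} $\varphi$ extends to an automorphism of $X$;
  \item\label{it:cr} the restriction of $\varphi$ to $Y_{\mathrm{cr}}$
    extends to an automorphism of $X$;
  \item\label{it:sgc} there are a permutation $\pi$ of $P_{m+1}(X)$,
    commuting with $\sigma$ and agreeing with $\varphi$ on $P_{m+1}(Y)$,
    and an automorphism $\gamma$ of $X$, such that
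    $\sgc_n(\pi)=\sgc_n(\gamma)$ for all $n\leq m$.
  \end{enumerate}
\end{Thm}

\begin{proof}
  Clearly \eqref{it:ext} implies \eqref{it:sgc}.

  Assume \eqref{it:sgc}. The permutation $\gamma^{-1}\pi$ of
  $P_{m+1}(X)$ has $\sgc_n=0$ for $n\leq m$. For $n>m$, the set $Q_n(X)$
  is not empty. We extend $\gamma^{-1}\pi$ to it by rotating one orbit
  and fixing the others, the amount of rotation being chosen so that
  $\sgc_n=0$. By Theorem~\ref{t:KRW}, some $\delta\in\Aut(X)$ agrees with
  $\gamma^{-1}\pi$ on $P_{m+1}(X)$. Then $\gamma\delta$ agrees with
  $\varphi$ on $Y_{\mathrm{cr}}$, which gives~\eqref{it:cr}.

  Assume \eqref{it:cr}. After composing $\varphi$ with an automorphism of
  $X$, we may suppose that $\varphi$ is the identity on
  $Y_{\mathrm{cr}}$. We define a permutation $\pi$ of the periodic
  points of $X$. If $n$ is crowded, let $\pi$ be the identity on
  $Q_n(X)$. Otherwise, extend the injection
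  $\varphi\colon Q_n(Y)\to Q_n(X)$ to a permutation of $Q_n(X)$ which
  commutes with $\sigma$. There are two orbits in $Q_n(X)\setminus Y$.
  Precomposing, if necessary, with an exchange of these orbits, and then
  with a rotation of one of them, we arrange that $s_n(\pi)=0$ and
  $g_n(\pi)=0$. Now $\pi$ agrees with $\varphi$ on all periodic points of
  $Y$, and all its signs and gyration numbers vanish. By
  Theorem~\ref{t:KRW}, for every $N$ the restriction of $\varphi$ to
  $P_N(Y)$ extends to an automorphism of $X$.
  Corollary~\ref{c:reduction} gives~\eqref{it:ext}.
\end{proof}

By Theorem~\ref{t:KRW}, the automorphism $\gamma$ enters
condition~\eqref{it:sgc} only through its action on the dimension group.
For full shifts the possible actions are known. Write the full shift on
$k\geq2$ symbols as a product of full shifts on alphabets of prime size.
For each prime $p$ dividing $k$, let $\sigma_p$ shift one factor with
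$p$ symbols and fix the other factors. Every automorphism is then the
product of an inert automorphism and of powers of the $\sigma_p$
\cite{Boyle&Lind&Rudolph:1988}.

\begin{Cor}\label{c:full}
  If $X$ is the full shift on $k$ symbols, then in
  Theorem~\ref{t:main}\eqref{it:sgc} one may take
  $\gamma=\prod_{p\mid k}\sigma_p^{e_p}$ with $0\leq e_p<m!$. In
  particular, it is decidable whether a given embedding into $X$ of a
  given proper sofic subshift of $X$ extends to an automorphism of $X$.
\end{Cor}

\begin{proof}
  The first assertion holds because $\sgc_n$ is a homomorphism into
  $\ZZ/n\ZZ$ which vanishes on inert automorphisms. From a presentation
  of a proper sofic subshift $Y$, one finds a word outside $L(Y)$, say of
  length $t$. Then $|Q_n(Y)|\leq k^t(k^t-1)^{n/t}$, while
  $|Q_n(X)|\geq k^n-2k^{n/2}$. So a bound $m$ can be computed, and only
  finitely many pairs $(\pi,\gamma)$ have to be tested.
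\end{proof}

We finish with two examples in which the criterion can be checked by
hand.

\begin{Ex}
  Let $X=\{0,1\}^\ZZ$, and let $Y$ be the golden mean shift, in which
  $11$ is forbidden. For $n\geq4$, the words $0^{n-2}11$ and $01^{n-1}$
  give two orbits in $Q_n(X)\setminus Y$. The set $Y_{\mathrm{cr}}$
  consists of one orbit of each of the lengths $1$, $2$ and $3$, and on
  it every automorphism of $Y$ agrees with a power of $\sigma$. Hence
  every automorphism of the golden mean shift extends to an automorphism
  of the full shift on two symbols.
\end{Ex}

\begin{Ex}
  Let $X=\{0,1,2,3\}^\ZZ$ and $Y=\{0,1\}^\ZZ\cup\{2,3\}^\ZZ$. The words
  $02^{n-1}$ and $12^{n-1}$ show that no $n\geq2$ is crowded, and every
  permutation of the fixed points of $X$ is induced by a permutation of
  the symbols. Hence every embedding of $Y$ into $X$ extends to an
  automorphism of $X$. This applies to the map which is $\sigma$ on
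  $\{0,1\}^\ZZ$ and the identity on $\{2,3\}^\ZZ$, although no product of
  it with a power of $\sigma$ is inert on $Y$.
\end{Ex}

\end{document}
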